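\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\p{\partial}
\def\n{\nabla}
\def\s{\sigma}
\def\k{\kappa}
\def\S{\Sigma}
\def\G{\Gamma}
\def\<{\langle}
\def\>{\rangle}
\def\V{\mathcal V}
\def\A{\mathcal A}
\def\W{\mathcal W}
\def\bt{\mathbf b_\theta}
\def\intr{\operatorname{int}}

\begin{document}

\title[Alexandrov--Fenchel inequalities without convexity]{An obstacle problem and Alexandrov--Fenchel inequalities without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp inequality between the total $k$-th mean curvature and the enclosed volume for every embedded capillary hypersurface in the half-space with contact angle $\theta\in(0,\frac\pi2]$. The curvature is integrated only over the points where it lies in the G\aa rding cone $\G_k$, and neither convexity nor star-shapedness is assumed. Hence the Alexandrov--Fenchel inequalities of Mei, Wang and Weng hold for all $k$-convex capillary hypersurfaces, and the volumetric Minkowski inequality which they conjectured is true for these angles. The same proof gives the sharp inequality for all closed $k$-convex hypersurfaces.
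\end{abstract}

\maketitle

\section{Introduction}

Among convex bodies of a given volume, the ball has the least total $k$-th mean curvature. This consequence of the Alexandrov--Fenchel inequalities reads
\begin{equation}\label{classical}
\int_{\p\Omega}H_k\,dA\ge (n+1)\,|\mathbb B^{n+1}|^{\frac{k+1}{n+1}}\,|\Omega|^{\frac{n-k}{n+1}},\qquad \Omega\subset\R^{n+1},
\end{equation}
where $H_k=\binom nk^{-1}\s_k(\k)$ and $\k$ is the vector of principal curvatures. It is natural to ask for \eqref{classical} when $\p\Omega$ is only \emph{$k$-convex}, that is, when $\k$ lies in the closure of $\G_k=\{\s_1>0,\dots,\s_k>0\}$. Trudinger \cite{Tru} proposed a proof by prescribed curvature equations, but it is incomplete (see \cite{GL,LL1}). Guan--Li \cite{GL} settled the star-shaped $k$-convex case by a curvature flow. Using optimal transport, Chang--Wang \cite{CW} and Qiu \cite{Qiu} removed star-shapedness at the price of $(k+1)$-convexity. For $k=1$, Agostiniani--Fogagnolo--Mazzieri \cite{AFM} treated all domains, with $|H_1|$ in place of $H_1$. For $2\le k\le n-1$ the $k$-convex case has, to our knowledge, remained open.

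This paper concerns the same question for capillary hypersurfaces. Let $n\ge2$ and $e:=-E_{n+1}$.

\begin{defn}
A capillary hypersurface is a smooth compact embedded hypersurface $\S\subset\bar\R^{n+1}_+$, not necessarily connected, with $\S\cap\p\R^{n+1}_+=\p\S$. It encloses, together with a part of $\p\R^{n+1}_+$, a bounded open set $\widehat\S$, and its outward unit normal satisfies $\<\nu,e\>=-\cos\theta$ along $\p\S$ for a constant $\theta\in(0,\pi)$.
\end{defn}

The models are the horizontal translates of the spherical caps
\begin{equation}\label{cap}
C_{\theta,r}=\{x\in\bar\R^{n+1}_+ : |x-r\cos\theta\, e|=r\},\qquad r>0 .
\end{equation}
Let $\bt$ be the volume enclosed by $C_{\theta,1}$. Wang--Weng--Xia \cite{WWX1} introduced the quermassintegrals $\V_{0,\theta}(\widehat\S)=|\widehat\S|$ and
\[
\V_{k+1,\theta}(\widehat\S)=\frac1{n+1}\Big(\int_\S H_k\,dA-\frac{\cos\theta\sin^k\theta}{n}\int_{\p\S}H^{\p\S}_{k-1}\,ds\Big),\qquad 1\le k\le n .
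\]
Mei--Wang--Weng \cite[Theorem 1.4]{MWW} bounded them sharply from below in terms of the volume when $\S$ is convex and $\theta\le\frac\pi2$. Our main result requires no condition on the shape of $\S$.

\begin{thm}\label{main}
Let $\S\subset\bar\R^{n+1}_+$ be any capillary hypersurface with contact angle $\theta\in(0,\frac\pi2]$. For $1\le k\le n-1$, put $\S_k:=\{x\in\S:\k(x)\in\G_k\}$. Then
\begin{equation}\label{mainineq}
\int_{\S_k}H_k\,\big(1+\cos\theta\<\nu,e\>\big)\,dA\ \ge\ (n+1)\,\bt^{\frac{k+1}{n+1}}\,|\widehat\S|^{\frac{n-k}{n+1}} .
\end{equation}
Equality holds if and only if $\S$ is a horizontal translate of a cap \eqref{cap}.
\end{thm}

For $k$-convex $\S$ the left-hand side equals $(n+1)\V_{k+1,\theta}(\widehat\S)$, which gives the following.

\begin{cor}\label{corAF}
Let $1\le k\le n-1$ and let $\S$ be a $k$-convex capillary hypersurface with $\theta\in(0,\frac\pi2]$. Then
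\[
\Big(\frac{\V_{k+1,\theta}(\widehat\S)}{\bt}\Big)^{\frac1{n-k}}\ge\Big(\frac{\V_{0,\theta}(\widehat\S)}{\bt}\Big)^{\frac1{n+1}},
\]
with equality only for spherical caps.
\end{cor}

The case $k=1$ of Theorem \ref{main} yields the inequality conjectured at the end of the discussion of the volumetric Minkowski inequality in \cite[Section 1]{MWW}. Here $H=nH_1$.

\begin{cor}\label{corMink}
Every capillary hypersurface with $\theta\in(0,\frac\pi2]$ satisfies
\[
\int_\S|H|\,dA-\sin\theta\cos\theta\,|\p\S|\ge n(n+1)\,\bt^{\frac2{n+1}}|\widehat\S|^{\frac{n-1}{n+1}},
\]
with equality only for spherical caps.
\end{cor}

The argument also applies when there is no boundary.

\begin{thm}\label{closed}
Let $\Omega\subset\R^{n+1}$ be a bounded open set with smooth boundary and let $1\le k\le n-1$. Then
\[
\int_{\p\Omega\cap\{\k\in\G_k\}}H_k\,dA\ge (n+1)\,|\mathbb B^{n+1}|^{\frac{k+1}{n+1}}\,|\Omega|^{\frac{n-k}{n+1}},
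\]
with equality if and only if $\Omega$ is a ball. In particular, \eqref{classical} holds for all $k$-convex domains.
\end{thm}

Two questions are not answered here. We do not treat $\theta>\frac\pi2$, because the set of gradients allowed by the boundary condition is then not convex. We also compare $\V_{k+1,\theta}$ only with the volume, and not with the intermediate quermassintegrals.

The proof takes place one dimension higher. We erect a steep wall $\psi$ over $\S$ and consider the largest function $u\le\psi$ whose graph is $k$-convex at low heights and $(k+1)$-convex at large heights. The total $\s_{k+1}$-curvature of this graph, weighted by the vertical component of the normal, is a conserved flux. In the lower zone it is bounded above by the left-hand side of \eqref{mainineq}. In the upper zone it is bounded below by the volume term, through comparison with a transport potential. No regularity theory for the capillary problem is needed. Instead we add a hierarchy of weak constraints which makes $u$ semiconvex, and we show that these constraints carry almost no curvature (Proposition \ref{cascade}).

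Several ingredients come from earlier work. The use of graphs over the domain and of their curvature integrals is due to Trudinger \cite{Tru}, and the use of optimal transport to Chang--Wang \cite{CW}. That the curvature of an envelope concentrates on the contact set is a principle familiar from pluripotential theory \cite{BT}. The restriction of $\s_k$ to $\G_k$ is suggested by the quasiconvexity theorem of Faraco--Zhong \cite{FZ}. For curvature measures of $k$-convex graphs without boundary, see Dai--Wang--Zhou \cite{DWZ}.

We close with related results. For convex capillary hypersurfaces, the whole family of quermassintegral inequalities was proved by Hu--Wei--Yang--Zhou \cite{HWYZ} for $\theta\le\frac\pi2$ and by Mei--Wang--Weng--Xia \cite{MWWX} for all $\theta$. Wang--Weng--Xia \cite{WWX2} proved a Minkowski inequality for star-shaped mean convex ones. For closed hypersurfaces, Li \cite{Li} and Sheng--Wang \cite{SW} replaced star-shapedness by a spiral version of it and by conditions involving axial symmetry, respectively. Li--Li proved the inequality between the two top quermassintegrals for $(n-1)$-convex topological spheres \cite{LL1}, and Minkowski's inequality with $|H|$ for surfaces in $\R^3$ \cite{LL2}.

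\medskip
\textit{The paper is organized as follows.} Section \ref{sec2} collects facts on capillary hypersurfaces and on the curvature of semiconvex graphs. In Section \ref{sec31} we solve the obstacle problem and prove a gradient estimate. Section \ref{sec32} contains the curvature estimates, and Section \ref{sec33} the proofs of the results above.

\section{Capillary hypersurfaces and graphs in the half-space}\label{sec2}

Throughout, $\theta\in(0,\frac\pi2]$, $1\le k\le n-1$, and
\[
N=n+1,\quad \Pi=\bar\R^N_+,\quad E=E_N,\quad c=\cos\theta,\quad \Omega=\widehat\S,\quad F=1-c\<\nu,E\>>0 .
\]
We write $x=(x',x_N)$, and $B_R$ is the open ball of radius $R$ about the origin.

\subsection{Preliminaries}
For a vector $\lambda$ and a number $t$, $\lambda+t$ is obtained by adding $t$ to each entry. We set $\s_0=1$, and $\G_0$ is the whole space. A symmetric form is said to lie in $\G_m$ if its eigenvalues with respect to a given inner product do. We use the following standard facts (see \cite{CNS}).
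\begin{itemize}
\item[(G1)] The forms in $\G_m$ make up an open convex cone. Its closure is $\bar\G_m=\{\s_1,\dots,\s_m\ge0\}$, and $\s_m=0$ on $\p\G_m$. Adding a nonnegative form preserves $\G_m$ and $\bar\G_m$, and does not decrease $\s_m$ on $\bar\G_m$.
\item[(G2)] Let $q\ne0$ be a covector. If $M\in\G_m$, then $M|_{\ker q}\in\G_{m-1}$. If $M|_{\ker q}\in\G_{m-1}$, then $M+\Theta\, q\otimes q\in\G_m$ for all large $\Theta$.
\end{itemize}
For $\lambda\in\R^N$ we have $\frac d{dt}\s_{m+1}(\lambda+t)=(N-m)\s_m(\lambda+t)$. Hence, for $\lambda\in\bar\G_m$, $m<N$ and $t\ge0$,
\begin{equation}\label{shift}
t\,\s_m(\lambda)\le\s_{m+1}(\lambda+t)-\s_{m+1}(\lambda)\le Nt\,\s_m(\lambda+t),
\end{equation}
and
\begin{equation}\label{root}
\lambda-t\notin\G_{m+1}\quad\Longrightarrow\quad\s_{m+1}(\lambda)\le Nt\,\s_m(\lambda).
\end{equation}
To see \eqref{root}, suppose $\s_{m+1}(\lambda)>0$. Then $\lambda\in\G_{m+1}$, so $\lambda-t'\in\p\G_{m+1}$ for some $t'\le t$. Apply \eqref{shift} to $\lambda-t'$.

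The outward conormal $\mu$ of $\p\S$ is a principal direction of $\S$, and the other principal curvatures are $\sin\theta$ times those of $\p\S\subset\R^n$ \cite{WWX1}. If $T_{k-1}$ is the Newton tensor, then $\operatorname{div}(T_{k-1}e^\top)=-k\s_k\<\nu,e\>$. Since $\<e,\mu\>=\sin\theta$, integration gives
\begin{equation}\label{bdry}
\int_\S H_k\<\nu,e\>\,dA=-\frac{\sin^k\theta}{n}\int_{\p\S}H_{k-1}^{\p\S}\,ds,\qquad (n+1)\V_{k+1,\theta}(\Omega)=\int_\S H_kF\,dA .
\end{equation}

\subsection{Graphs and optimal transport}
For $p\in\R^N$ put
\[
w(p)=(1+|p|^2)^{-1/2},\qquad g(p)=I+p\otimes p,\qquad \xi(p)=w(p)\,p-cE .
\]
Then $D\xi=w\,g^{-1}$, so $\xi$ is $1$-Lipschitz. For a symmetric matrix $M$, let $\k(p,M)\in\R^N$ be the vector of eigenvalues of $D\xi(p)M$. Thus $\k[f]:=\k(\n f,D^2f)$ consists of the principal curvatures of the graph of $f$. The capillary condition is encoded in the set
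\[
K:=\{\xi_N\ge0\}=\big\{p_N\ge\cot\theta\sqrt{1+|p'|^2}\big\}.
\]
It is the epigraph of a nonnegative convex function with Lipschitz constant $\cot\theta$, and $|\xi(K)|=\bt$. We also use the strictly convex function
\[
\beta(x)=\sqrt{1+|x|^2}+(1+\cot\theta)x_N .
\]
On $\p\Pi$ we have $K+t\n\beta\subset\intr K$ for $t>0$, and $A\n\beta\in\intr K$ for $A>\cot\theta$.

\begin{prop}\label{transport}
For every $\varepsilon>0$ there is $\varphi\in C^\infty(\R^N)$ with bounded gradient such that $D^2\varphi>0$, $\n\varphi\in\intr K$ on $\p\Pi$, and
\[
\int_\Omega\s_{k+1}(\k[\varphi])\,dx\ge\binom N{k+1}\bt^{\frac{k+1}N}|\Omega|^{1-\frac{k+1}N}-\varepsilon .
\]
\end{prop}

\begin{proof}
For large $j$ let $K_j=K\cap\bar B_j$ and $b_j=|\xi(K_j)|$, so that $b_j\to\bt$. By Brenier's theorem \cite{Bre}, the gradient of a convex function $\varphi_0$ pushes $b_j|\Omega|^{-1}dx|_\Omega$ forward to $\det D\xi\,dp|_{K_j}$. Replace $\varphi_0$ by the supremum of its supporting affine functions with slope in $K_j$. This does not change it on $\Omega$, and since $K_j$ is convex we now have $\n\varphi_0\in K_j$ a.e.\ in $\R^N$.

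By McCann \cite{McC}, the Jacobian equation holds a.e.\ with the Alexandrov Hessian. That is, $\s_N(\k[\varphi_0])=b_j/|\Omega|$ a.e.\ in $\Omega$. Maclaurin's inequality gives $\s_{k+1}(\k[\varphi_0])\ge\binom N{k+1}(b_j/|\Omega|)^{(k+1)/N}$. Now mollify $\varphi_0$ and add a small multiple of $\beta$. The first and second derivatives of these approximations converge a.e., and Fatou's lemma gives the assertion.
\end{proof}

\subsection{Curvature of semiconvex graphs}
Fix $\tau>0$. Let $v:\Pi\to\R$ be Lipschitz with $v+|x|^2/(4\tau)$ convex. Let $\p v(x)$ be the set of $p$ such that $v(\bar x)\ge v(x)+\<p,\bar x-x\>+o(|\bar x-x|)$ for $\bar x\in\Pi$. For $y\in\R^N$ put
\[
v_\tau(y)=\min_{x\in\Pi}\Big(v(x)+\frac{|x-y|^2}{2\tau}\Big).
\]
Let $X(y)$ be the minimizer, and set $P=(y-X)/\tau=\n v_\tau$, $Z=v(X)$ and $w=w(P)$.

This is Minty's parametrization (see \cite{AA}), and it has the following standard properties. The map $y\mapsto(X,P)$ is a bijection onto the graph of $\p v$, with Lipschitz constant depending only on $\tau$. Almost everywhere, $DX=I-\tau DP$ is symmetric and nonnegative, and $dZ=\<P,dX\>$. Uniform convergence of $v$ implies uniform convergence of $X$, $P$ and $Z$. Finally, if two functions agree on a relatively open set $U\subset\Pi$, then their parametrizations agree on $X^{-1}(U)$.

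Let $\W$ be the class of those $v$ which in addition satisfy
\begin{equation}\label{nearwall}
\xi_N(p)\ge-\frac{x_N}{\tau\sin\theta}\qquad\text{whenever } x_N>0,\ p\in\p v(x).
\end{equation}
This class is closed under uniform limits with bounded Lipschitz constants. For $v\in\W$ define a Lipschitz map and an open set by
\[
\Xi=\Big(\xi'(P),\ \max\Big\{\xi_N(P),-\frac{X_N}{\tau\sin\theta}\Big\}\Big),\qquad G=\{X_N>0\}\cup\{P\in\intr K\}.
\]
On $G$ the map $P$ is bounded and $\Xi=\xi(P)$. Off $G$ we have $X_N=\Xi_N=0$. Define the curvature densities $S_i=S_i[v]$ by
\[
\det(DX+tD\Xi)=\sum_{i=0}^Nt^iS_i .
\]
They vanish a.e.\ off $G$. If $v$ is $C^2$ on an open set $U\subset\R^N_+$, then $S_i\,dy=\s_i(\k[v])\,dx$ over $U$. If $v_l\to v$ uniformly in $\W$, then $S_i[v_l]\to S_i[v]$ weakly$^*$ in $L^\infty$, by the weak continuity of minors of uniformly Lipschitz maps \cite{Dac}. Integrals without a measure are taken with respect to $dy$.

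\begin{prop}\label{conserve}
Let $v,\tilde v\in\W$ tend to $+\infty$ at infinity. Let $\zeta\in C_c^\infty(B_{R+1})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_R$. Let $\chi$ be a smooth nonincreasing function, equal to $1$ near $-\infty$ and to $0$ near $+\infty$, and put $\eta=-\chi'$.
\begin{enumerate}
\item If $v=\tilde v$ outside $B_{R-1}$, then $\int\zeta(X)S_i$ is the same for $v$ and $\tilde v$. If moreover $\tilde v$ is convex, this number lies in $[0,|B_{R+3}|]$.
\item If $\{v>z_0\}=\{\tilde v>z_0\}$, $v=\tilde v$ on this set, and $\operatorname{supp}\eta\subset(z_0,\infty)$, then $\int\chi(Z)S_{k+1}$ is the same for $v$ and $\tilde v$.
\item If $S_0,\dots,S_k\ge0$, then
\[
(k+1)\int\chi(Z)S_{k+1}\le\int\eta(Z)\<P,\Xi\>S_k+C(N)\sum_{i<k}\int|\eta^{(k-i)}(Z)|\,S_i .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Define $(N-1)$-forms $\vartheta_i$ by
\[
\sum_it^i\vartheta_i=\sum_{a=1}^N(-1)^{a-1}\,\Xi_a\bigwedge_{b\ne a}(dX_b+t\,d\Xi_b),\qquad \vartheta_{-1}=0 .
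\]
They vanish a.e.\ off $G$, and $d\vartheta_i=(i+1)S_{i+1}\,dy$ in the sense of distributions. Therefore
\begin{equation}\label{stokes}
(i+1)\int fS_{i+1}=-\int df\wedge\vartheta_i
\end{equation}
for every Lipschitz $f$ such that $G\cap\operatorname{supp}f$ is bounded. Taking $f=\chi(Z)$ gives (2). Taking $f=\zeta(X)$ gives the first claim of (1) for $i\ge1$, while $\int\zeta(X)S_0=\int_\Pi\zeta\,dx$ by the area formula.

Let $\tilde v$ be convex. Then $DP\ge0$, so all $S_i\ge0$ (see Proposition \ref{pointwise}(1)). For $y\in G$, the point $(X+wP,Z-w)$ is the lowest point, on its vertical line, of the closed unit neighbourhood of the epigraph of $\tilde v$. Hence $X+\Xi$ is injective on $G$. Its Jacobian is $\sum_iS_i$ and $|\Xi|\le2$, so the area formula completes the proof of (1).

On $G$ we have $\<P,dX\>=dZ$ and $\<P,d\Xi\>=-dw$. Taking the wedge product of $\<P,dX+t\,d\Xi\>$ with $\sum t^i\vartheta_i$ and comparing coefficients, we find
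\[
\<P,\Xi\>S_i\,dy=dZ\wedge\vartheta_i-dw\wedge\vartheta_{i-1}.
\]
Set $I_i(\eta,m)=\int\eta(Z)w^m\,dZ\wedge\vartheta_i$. The last identity and \eqref{stokes} with $f=\eta(Z)w^{m+1}$ yield
\[
I_i(\eta,m)=\int\eta(Z)w^m\Big(\<P,\Xi\>-\frac{i\,w}{m+1}\Big)S_i-\frac1{m+1}I_{i-1}(\eta',m+1).
\]
By \eqref{stokes}, the left-hand side of (3) is $I_k(\eta,0)$. Iterating, and using $|w\<P,\Xi\>|\le2$, we obtain (3).
\end{proof}

The densities $S_i$ include the curvature of the ridges of the graph. We describe them pointwise by finite matrices.

\begin{prop}\label{pointwise}
Let $v\in\W$, let $P$ be differentiable at $y\in G$, and put $\mathsf B=DP(y)$. For $0<\rho<\tau$ set
\[
J_\rho=\det(I-(\tau-\rho)\mathsf B)>0,\qquad M_\rho=\mathsf B(I-(\tau-\rho)\mathsf B)^{-1},\qquad \k^\rho=\k(P,M_\rho).
\]
\begin{enumerate}
\item As $\rho\downarrow0$, $M_\rho$ is nondecreasing and $J_\rho\s_i(\k^\rho)\to S_i(y)$.
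\item For $x\in\Pi$, $v(x)\ge Z+\<P,x-X\>+\frac12M_\rho(x-X,x-X)+o(|x-X|^2)$.
\item If a $C^2$ function $f$ touches $v$ from below at $X$, with $\n f(X)=P$ and $M:=D^2f(X)>-I/\tau$, then $M_\rho\ge M(I+\rho M)^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Monotonicity is seen in an eigenbasis of $\mathsf B$. Moreover,
\[
J_\rho\det(I+tD\xi\, M_\rho)=\det\big(I-(\tau-\rho)\mathsf B+tD\xi\,\mathsf B\big)\to\det(DX+tD\Xi).
\]
This proves (1).

For (2), choose $h$ with $(I-(\tau-\rho)\mathsf B)h=x-X$, and expand $v(x)\ge v_\tau(y+h)-|x-y-h|^2/(2\tau)$ to second order. The linear term is $\<P,x-X\>$. Twice the quadratic term is
\[
\<\mathsf Bh,h\>-\frac{(\tau-\rho)^2}\tau|\mathsf Bh|^2\ge\<\mathsf Bh,h\>-(\tau-\rho)|\mathsf Bh|^2=M_\rho(x-X,x-X).
\]

For (3), define $f_\tau$ like $v_\tau$, minimizing over a small ball of $\R^N$ about $X$. Then $f_\tau$ touches $v_\tau$ from below at $y$, so $\mathsf B\ge D^2f_\tau(y)=M(I+\tau M)^{-1}$. Now apply the matrix monotone map $\mathsf B\mapsto M_\rho$.
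\end{proof}

\section{A priori estimates}\label{sec3}

\subsection{The obstacle problem and the gradient estimate}\label{sec31}
The construction depends on parameters $\varepsilon\in(0,1)$, $L\ge1$, $\delta>0$ and $\Lambda_{k+1}<\dots<\Lambda_N$, which are chosen in this order.

Fix $R_0$ such that $\beta-R_0\le-1$ on the unit neighbourhood of $\bar\Omega$ in $\Pi$. Put $R=2R_0+1$, so that $\beta-R_0\ge|x|/2$ on $\Pi\setminus B_{R-1}$. Fix $\zeta$ as in Proposition \ref{conserve}. These objects depend only on $\S$. Take $\varphi$ from Proposition \ref{transport}, add a constant to it, and define $z_1$, so that
\[
\min_{\Pi\cap\bar B_R}\varphi=L+1,\qquad z_1=1+\max_{\Pi\cap\bar B_R}\varphi .
\]
Choose $A>2+\cot\theta$ so large that $\underline u:=A(\beta-R_0)>\max\{\varphi,z_1+4\}$ on $\Pi\setminus B_{R-1}$.

The field $\nu-cE$ is transversal to $\S$, and it is tangent to $\p\Pi$ along $\p\S$. Hence $(x,d)\mapsto x+d\,(\nu(x)-cE)$ gives coordinates on a collar of $\S$ in $\Pi$, with $d<0$ in $\Omega$. Extend $\nu$ and $F$ independently of $d$. Then $\nu$ is normal to the level sets of $d$, and
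\[
\n d=\nu/F,\qquad dx=(F+O(d))\,dA\,dd .
\]
The eigenvalues of $D\nu$ are $0$ and $\k_i/(1+d\k_i)$.

Let $\varpi$ be smooth and nondecreasing, with $\varpi(t)=-1$ for $t\le-2$, $\varpi(t)=t$ on $[-\frac12,z_1+2]$, and $\varpi(t)=z_1+3$ for $t\ge z_1+4$. For small $\delta$, extend $\psi_1=\varpi(d/\delta)$ to $\Pi$ by constants. The obstacle is
\[
\psi=\psi_1+\mathsf m(\underline u-\psi_1),
\]
where $\mathsf m$ is smooth and $\mathsf m(t)\ge\max\{t,0\}$, with equality for $|t|\ge1$. By construction,
\begin{itemize}
\item $\psi\ge\underline u$ on $\Pi$, $\psi=\underline u$ outside $B_{R-1}$, and $\psi\le0$ on $\Omega$;
\item $\{0\le\psi\le z_1+1\}$ is the set $U_\delta:=\{0\le d\le\delta(z_1+1)\}$, and $\psi=d/\delta$ near it.
\end{itemize}
Near $U_\delta$ we have $\xi(\n\psi)=(1+\delta^2F^2)^{-1/2}\nu-cE$. It follows that
\begin{equation}\label{psi}
\n\psi\notin\intr K\ \text{ on }U_\delta\cap\p\Pi,\qquad \k[\psi]\to(\k,0)\ \text{ uniformly on $U_\delta$ as }\delta\to0,
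\end{equation}
the convergence being up to the order of the entries.

Choose $\ell_1>1+\sup_\Pi(|\n\psi|+|\n\varphi|+|\n\underline u|)$. Then choose $\ell_2>\ell_1$ such that $(p',\ell_2)\in\intr K$ for all $|p'|\le\ell_1+1$. Put
\[
Q=\{|p'|<\ell_1+1,\ |p_N|<\ell_2+1\},\qquad w_0=\inf_Qw,\qquad C_0=1+\sup_\Pi\|D^2\psi\| .
\]
None of these depends on the $\Lambda_m$. Finally, let $0=\Lambda_k<\Lambda_{k+1}<\dots<\Lambda_N$ and $\tau=w_0^2/(2\Lambda_N)$, and set
\[
a_{k+1}(z)=\Lambda_{k+1}\min\{1,(L+1-z)_+\},\qquad a_m(z)=\Lambda_m\quad\text{for } m\ne k+1 .
\]

\begin{defn}
A vector $\lambda\in\R^N$ is admissible at $(z,p)$ if $\lambda+a_m(z)w(p)\in\G_m$ for all $k\le m\le N$. It is weakly admissible if this holds with $\bar\G_m$. A $C^2$ function $f$ is admissible at $x$ if $\k[f](x)$ is admissible at $(f(x),\n f(x))$. It is a test function at $x$ if in addition $\n f(x)\in Q$ and, in case $x\in\p\Pi$, $\n f(x)\in\intr K$.

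The class $\A$ consists of the functions on $\Pi$ which, near each point $x$, are the maximum of finitely many test functions at $x$. The set of uniform limits of functions in $\A$ is denoted by $\bar\A$.
\end{defn}

Admissibility of $f$ means that $D^2f+a_m(f)g(\n f)\in\G_m$ with respect to the inner product $g(\n f)$. Being a test function is an open condition. It is preserved when a positive constant is subtracted, because $a_m$ is nonincreasing. The class $\A$ is closed under maxima and contains $\varphi$ and $\underline u$. Its members are uniformly Lipschitz, and the condition for $m=N$ shows that $v+|x|^2/(4\tau)$ is convex for $v\in\A$.

\begin{prop}\label{ridge}
We have $\bar\A\subset\W$. If $v\in\A$ and $p\in\p v(x)$, then some function with gradient $p$ at $x$ is admissible at $x$ and touches $v$ from below there.
\end{prop}

\begin{proof}
The set $\p v(x)$ is the convex hull of the gradients of the active test functions, plus the ray $\{-tE:t\ge0\}$ if $x\in\p\Pi$. Let $f_0,f_1$ be admissible at $x$ and touch $v$ from below there. Put $q=\n f_1(x)-\n f_0(x)$, and for $0<t<1$ let
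\[
f=(1-t)f_0+tf_1+\Theta(f_1-f_0)^2 .
\]
Near $x$ we have $f\le\max\{f_0,f_1\}\le v$. If $q=0$, then $f$ is admissible at $x$ by (G1). If $q\neq0$, then the three inner products $g(\n f_0)$, $g(\n f_1)$, $g(\n f)$ at $x$ coincide on $\ker q$. By (G2) and (G1), the restriction of $D^2f+a_mg$ to $\ker q$ lies in $\G_{m-1}$. By (G2) again, $f$ is admissible at $x$ for large $\Theta$. If $x\in\p\Pi$, the same argument with $q=E$ applies to $f_0-tx_N+\Theta x_N^2$ for $t>0$. This proves the second assertion.

It remains to check \eqref{nearwall} for $v\in\A$. Let $x_N>0$ and $p\in\p v(x)\setminus K$. Let $\mathsf n$ be the unit vector pointing from $p$ to the nearest point of the convex set $K$. Then $\mathsf n_N\ge\sin\theta$. The point $\bar x=x-t\mathsf n$ with $t=x_N/\mathsf n_N$ lies on $\p\Pi$, so there is $\bar p\in\p v(\bar x)\cap K$. Semiconvexity gives
\[
-\xi_N(p)\le\operatorname{dist}(p,K)\le\<\bar p-p,\mathsf n\>\le\frac t{2\tau}\le\frac{x_N}{\tau\sin\theta}.\qedhere
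\]
\end{proof}

Now define
\[
u=\sup\{v\in\A:\ \underline u\le v\le\psi\}.
\]
The competitors are uniformly Lipschitz, closed under maxima, and equal to $\underline u$ outside $B_{R-1}$. Hence $u$ is a uniform limit of competitors, and $u\in\bar\A$.

\begin{prop}\label{gradient}
No test function touches $u$ from below at a point where $u<\psi$. Moreover, the parametrization of $u$ satisfies $P\in Q$ on $G$.
\end{prop}

\begin{proof}
Suppose a test function $f$ touches $u$ from below at $x_0$, and $u(x_0)<\psi(x_0)$. For small $r,t>0$, the function $\tilde f=f+t(r^2-2|x-x_0|^2)$ is a test function, and is less than $\psi$, at each point of $\Pi\cap\bar B_r(x_0)$. Choose a competitor $v$ with $u-v<tr^2$. Replacing $v$ by $\max\{v,\tilde f\}$ in this ball gives a competitor which exceeds $u$ at $x_0$, a contradiction.

Put $\gamma(h)=\ell_1|h'|+\ell_2|h_N|$. We claim that $u(\bar x)-u(x)\le\gamma(\bar x-x)$ for all $x,\bar x\in\Pi$. Otherwise, for some competitor $v$, the function $v(\bar x)-u(x)-\gamma(\bar x-x)$ has a positive supremum. This function is at most $\psi(x)-u(x)-|\bar x-x|$. So the supremum is attained at a pair $(x,\bar x)$, and $u(x)<\psi(x)$.

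Let $f$ be a test function touching $v$ from below at $\bar x$. If $\bar x\in\p\Pi$ and $x\notin\p\Pi$, maximality gives $\p_Nf(\bar x)\le-\ell_2$, which contradicts $\n f(\bar x)\in K$. In all other cases
\[
\tilde f=f(\,\cdot+\bar x-x)-\big(v(\bar x)-u(x)\big)
\]
touches $u$ from below at $x$. If $x\in\p\Pi$ and $\bar x\notin\p\Pi$, maximality gives $\p_Nf(\bar x)=\ell_2$, so $\n f(\bar x)\in\intr K$. Since $v(\bar x)>u(x)$, in each of these cases $\tilde f$ is a test function at $x$. This contradicts the first part and proves the claim.

The claim gives $|P'|\le\ell_1$ and $P_N\le\ell_2$ everywhere, and $P_N\ge-\ell_2$ where $X_N>0$. On the rest of $G$ we have $P\in K$, so $P_N\ge0$.
\end{proof}

\subsection{Curvature estimates}\label{sec32}
For a linear combination $\Phi=\sum c_i\s_i$, whose coefficients may depend on $y$, we write $\Phi[v]=\sum c_iS_i[v]$. For example, $\s_i(\,\cdot+a)[v]$ is the coefficient of $t^{N-i}$ in $\mathsf q(t+a)$, where $\mathsf q(t)=\sum_iS_it^{N-i}$. We split $G$, for the function $u$, into the free set and the contact set:
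\[
\mathcal N=\{y\in G:u(X)<\psi(X)\},\qquad \mathcal C=G\setminus\mathcal N .
\]

\begin{prop}\label{structure}
For $v\in\bar\A$, almost everywhere,
\begin{equation}\label{positive}
\s_i\big(\cdot+a_m(Z)w\big)[v]\ge0\qquad(0\le i\le m,\ k\le m\le N).
\end{equation}
Now let $v=u$. At a.e.\ $y\in G$ where not all $S_i$ vanish, there are vectors $\lambda^\rho$, weakly admissible at $(Z,P)$, such that $J_\rho\s_i(\lambda^\rho)\to S_i$ for all $i$ as $\rho\downarrow0$. For small $\rho$ they have the following properties.
\begin{enumerate}
\item If $y\in\mathcal N$, then $\lambda^\rho$ is not admissible.
\item If $y\in\mathcal C$, then at most one entry of $\lambda^\rho$ exceeds $C_0$.
\end{enumerate}
\end{prop}

\begin{proof}
First let $v\in\A$. On $G$ we have $P\in Q$, so the function provided by Proposition \ref{ridge} has Hessian $M>-I/\tau$. By Proposition \ref{pointwise}(3), $\k^\rho$ is admissible for small $\rho$, and \eqref{positive} follows from Proposition \ref{pointwise}(1). It extends to $\bar\A$ because the densities converge weakly$^*$ and the coefficients converge uniformly.

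Now let $v=u$, and fix a point $y\in G$ of differentiability at which \eqref{positive} holds and $\mathsf q\not\equiv0$. The ordered entries of $\k^\rho$ are monotone in $\rho$. So some number $r\ge0$ of them tend to $+\infty$, and the others tend to a vector $\k'\in\R^{N-r}$. Since $J_\rho\prod_i(t+\k_i^\rho)\to\mathsf q(t)$, we get $\mathsf q(t)=J\prod_i(t+\k_i')$ with $J>0$. Thus \eqref{positive} says that $\k'+a_mw\in\bar\G_{m-r}$ whenever $m>r$.

Fix $t>0$. Applying (G2) $r$ times shows that $\k'+a_mw+t$, extended by $r$ sufficiently large entries, lies in $\G_m$. Hence $\k^\rho+t$ is admissible for small $\rho$. Let $t_\rho\ge0$ be the least number for which $\lambda^\rho:=\k^\rho+t_\rho$ is weakly admissible. Then $t_\rho\to0$, and so $J_\rho\s_i(\lambda^\rho)\to S_i$.

Let $y\in\mathcal N$ and suppose that $\lambda^\rho$ is admissible. Then $t_\rho=0$ by minimality. By Proposition \ref{pointwise}(2), the quadratic polynomial with value $Z$, gradient $P$ and Hessian $M_\rho-tI$ at $X$ touches $u$ from below. For small $t>0$ it is a test function, because $P\in Q$, and $P\in\intr K$ if $X\in\p\Pi$. This contradicts Proposition \ref{gradient}.

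If $y\in\mathcal C$, Proposition \ref{pointwise}(2) gives $M_\rho\le D^2\psi(X)$ on the hyperplane $E^\perp$. Since $g\ge I$ and $w\le1$, assertion (2) follows from the min-max principle.
\end{proof}

The constraints of order $m\ge k+2$ were added only to make $u$ semiconvex. The next estimate shows that they can be made negligible.

\begin{prop}\label{cascade}
The constants $\Lambda_{k+1}<\dots<\Lambda_N$ can be chosen so that $u$ satisfies
\[
\int_{\mathcal N}(S_{k+1})_+\le\varepsilon,\qquad\int_{\mathcal N\cap\{Z\le L\}}S_k\le\varepsilon w_0 .
\]
\end{prop}

\begin{proof}
Fix $y$ and $\lambda=\lambda^\rho$ as in Proposition \ref{structure}, and put $\lambda_{(m)}=\lambda+a_m(Z)w\in\bar\G_m$. Let $Y_m=1$ if $y\in\mathcal N$ and $\lambda_{(i)}\in\G_i$ for all $k\le i\le m$. Otherwise let $Y_m=0$. Then $Y_N=0$, and for $k\le m<N$,
\begin{equation}\label{Y}
Y_m\,\s_{m+1}(\lambda_{(m+1)})=Y_{m+1}\,\s_{m+1}(\lambda_{(m+1)}),
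\end{equation}
because $\s_{m+1}$ vanishes on $\p\G_{m+1}$.

Let $k\le m<N$. If $Y_m=0$, then $\lambda-C_0\notin\G_{m+1}$. For $y\in\mathcal N$ this follows from (G1). For $y\in\mathcal C$ it holds because a vector in $\G_2$ has at least two positive entries. So \eqref{root} gives
\[
(1-Y_m)\,\s_{m+1}(\lambda_{(m)})\le N(\Lambda_m+C_0)\,\s_m(\lambda+\Lambda_m).
\]
By \eqref{shift} we also have
\[
-\s_{m+1}(\lambda_{(m)})\le N\Lambda_m\s_m(\lambda+\Lambda_m)-\s_{m+1}(\lambda+\Lambda_m).
\]
Adding these two inequalities, we obtain
\[
-Y_m\s_{m+1}(\lambda_{(m)})\le\mathcal R_m(\lambda):=N(2\Lambda_m+C_0)\s_m(\lambda+\Lambda_m)-\s_{m+1}(\lambda+\Lambda_m).
\]
Together with \eqref{shift} and \eqref{Y}, this yields
\begin{equation}\label{step}
(a_{m+1}-a_m)\,w\,Y_m\s_m(\lambda_{(m)})\le Y_{m+1}\s_{m+1}(\lambda_{(m+1)})+\mathcal R_m(\lambda).
\end{equation}
For $m\ge k+1$ the factor $(a_{m+1}-a_m)w$ is at least $t_m:=(\Lambda_{m+1}-\Lambda_m)w_0$. Downward induction from $Y_N=0$, followed by \eqref{step} for $m=k$, gives
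\begin{gather*}
0\le Y_{k+1}\s_{k+1}(\lambda_{(k+1)})\le\mathcal R(\lambda),\qquad \mathcal R:=\sum_{m=k+1}^{N-1}\frac{\mathcal R_m}{t_{k+1}\cdots t_m},\\
0\le a_{k+1}(Z)\,w\,Y_k\s_k(\lambda)\le(\mathcal R+\mathcal R_k)(\lambda).
\end{gather*}

If $y\in\mathcal N$, then $\s_k(\lambda)=Y_k\s_k(\lambda)$ and $\s_{k+1}(\lambda)\le Y_{k+1}\s_{k+1}(\lambda_{(k+1)})$. The latter inequality follows from \eqref{root} with $t=0$ when $Y_k=0$, and from \eqref{shift} and \eqref{Y} when $Y_k=1$. Multiply by $J_\rho$ and let $\rho\downarrow0$. We find that $\mathcal R[u]$ and $(\mathcal R+\mathcal R_k)[u]$ are nonnegative a.e.\ in $\R^N$, and that
\begin{equation}\label{onN}
S_{k+1}\le\mathcal R[u],\qquad a_{k+1}(Z)\,w\,S_k\le(\mathcal R+\mathcal R_k)[u]\qquad\text{a.e.\ on }\mathcal N .
\end{equation}

Each $\mathcal R_m$ is a combination of the $\s_i$ with constant coefficients, and $u$ equals the convex function $\underline u$ outside $B_{R-1}$. By Proposition \ref{conserve}(1),
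\[
\Big|\int\zeta(X)\,\mathcal R_m[u]\Big|\le D_m,
\]
where $D_m$ depends only on $N$, $R$, $C_0$ and $\Lambda_m$. In particular it does not depend on $\Lambda_{m+1},\dots,\Lambda_N$. Choose $\Lambda_{k+1}\ge(D_k+1)/(\varepsilon w_0^2)$. Then choose $\Lambda_{m+1}$ successively so that $t_m\ge\max\{1,ND_m/\varepsilon\}$. This gives $\int\zeta(X)\mathcal R[u]\le\varepsilon$. Since $\zeta(X)=1$ on $\mathcal N$, and $a_{k+1}(Z)=\Lambda_{k+1}$ for $Z\le L$, both estimates follow from \eqref{onN}.
\end{proof}

We turn to the contact set. Let $\s_k^+$ equal $\s_k$ on $\G_k$ and $0$ elsewhere. It is a continuous function.

\begin{prop}\label{contact}
Let $\mathcal C'=\mathcal C\cap\{0\le Z\le z_1+1\}$. The map $X$ sends $\mathcal C'$ injectively into $U_\delta$, and a.e.\ on $\mathcal C'$
\[
\<P,\Xi\>\le\delta^{-1},\qquad S_k\le\s_k^+(\k[\psi](X))\det DX,\qquad |S_{k+1}|\le C(\S)\det DX,
\]
provided $\delta$ is small.
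\end{prop}

\begin{proof}
Let $y\in\mathcal C'$. Then $X\in U_\delta$ and $P\in\p\psi(X)$. If $X\in\p\Pi$, then $P=\n\psi(X)-tE$ with $t\ge0$. By \eqref{psi} this point is not in $\intr K$, which contradicts $y\in G$. So $X$ is an interior point and $P=\n\psi(X)=\nu/(\delta F)$. This gives the injectivity, and also $\<P,\Xi\>\le|P|-cP_N=\delta^{-1}$.

By Proposition \ref{pointwise}(2), $M_\rho\le D^2\psi(X)$ for all $\rho$. Hence $M_\rho$ converges to a finite matrix $M\le D^2\psi(X)$, and $S_i=\s_i(\lambda)\det DX$ with $\det DX>0$ and $\lambda=\k(P,M)$. By \eqref{positive}, $\lambda\in\bar\G_k$. So (G1) gives $\s_k(\lambda)\le\s_k^+(\k[\psi])$. Finally, the entries of $\lambda$ are bounded above by \eqref{psi} and have nonnegative sum, so $|\lambda|\le C(\S)$.
\end{proof}

\subsection{The Alexandrov--Fenchel inequalities}\label{sec33}

\begin{proof}[\textbf{Proof of inequality \eqref{mainineq}}]
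Choose the $\Lambda_m$ by Proposition \ref{cascade}. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Put
\[
\chi_0(z)=\chi(z/L),\qquad\chi_1(z)=\chi(z-z_1),\qquad\eta=-\chi_0' .
\]
Unless stated otherwise, the densities are those of $u$.

\emph{Step 1: the upper zone.} The function $v=\max\{u,\varphi\}$ belongs to $\bar\A$ and satisfies $v\ge L+1$. So $a_{k+1}(v)=0$, and \eqref{positive} gives $S_{k+1}[v]\ge0$. On $\Omega$ we have $u\le0$, hence $v=\varphi<z_1$ there. Moreover, $\{v>z_1-1\}=\{u>z_1-1\}$, and $v=u$ on this set. Proposition \ref{conserve}(2) therefore gives
\begin{equation}\label{s1}
\int_\Omega\s_{k+1}(\k[\varphi])\,dx\le\int\chi_1(Z)S_{k+1}[u].
\end{equation}

\emph{Step 2: between the zones.} The function $\chi_1-\chi_0$ takes values in $[0,1]$ and vanishes outside $[0,z_1+1]$. By Propositions \ref{cascade} and \ref{contact} and the area formula,
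\begin{equation}\label{s2}
\int(\chi_1-\chi_0)(Z)\,S_{k+1}\le\varepsilon+C(\S)\,|U_\delta| .
\end{equation}

\emph{Step 3: the lower zone.} By \eqref{positive}, $S_0,\dots,S_k\ge0$. On $\{Z\le L\}$ we have $\zeta(X)=1$, so Proposition \ref{conserve}(1) bounds the integrals of these densities over that set by $|B_{R+3}|$. Also $|\eta^{(i)}|\le CL^{-2}$ for $1\le i\le k$. Hence Proposition \ref{conserve}(3) gives
\[
(k+1)\int\chi_0(Z)S_{k+1}\le\int\eta(Z)\<P,\Xi\>S_k+CL^{-2},
\]
where $C$ depends only on $\S$ and $\chi$. On $\mathcal N$ we use $\<P,\Xi\>\le2/w_0$ and Proposition \ref{cascade}. On $\mathcal C$ we use Proposition \ref{contact}. The result is
\begin{equation}\label{s3}
(k+1)\int\chi_0(Z)S_{k+1}\le\frac1\delta\int_{U_\delta}\eta\Big(\frac d\delta\Big)\,\s_k^+(\k[\psi])\,dx+C\varepsilon+CL^{-2}.
\end{equation}

Combining \eqref{s1}, \eqref{s2} and \eqref{s3} gives an inequality which no longer involves $u$ or the $\Lambda_m$. Let $\delta\to0$ in it. Then $|U_\delta|\to0$. Since $\int\eta=1$ and $dx=(F+O(d))\,dA\,dd$, it follows from \eqref{psi} that the first term on the right of \eqref{s3} tends to $\int_\S\s_k^+(\k)F\,dA$. Next let $L\to\infty$, and then $\varepsilon\to0$. By Proposition \ref{transport},
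\[
(k+1)\binom N{k+1}\bt^{\frac{k+1}N}|\Omega|^{1-\frac{k+1}N}\le\int_{\S_k}\s_k(\k)F\,dA .
\]
As $(k+1)\binom N{k+1}=N\binom nk$, this is \eqref{mainineq}.
\end{proof}

\begin{proof}[\textbf{Proof of the equality case in Theorem \ref{main}}]
On $C_{\theta,1}$ we have $F=\<x,\nu\>$, so $\int_{C_{\theta,1}}F\,dA=N\bt$. Hence caps give equality.

Conversely, suppose that equality holds for $\S$, and write $|\Omega|=\bt r^N$. Deform $\S$ with a normal speed $f\in C_c^\infty(\S_k\setminus\p\S)$. For short times the curvature stays in $\G_k$ on the support of $f$, and $\int_\S H_k\<\nu,e\>\,dA$ is constant by \eqref{bdry}. The first variation of the left-hand side of \eqref{mainineq} is therefore $(n-k)\int H_{k+1}f\,dA$. That of the right-hand side is $(n-k)r^{-k-1}\int f\,dA$. Since \eqref{mainineq} holds for the deformed hypersurfaces, we get $H_{k+1}=r^{-k-1}$ on $\S_k$. By Maclaurin's inequalities, $H_k\ge r^{-k}$ on $\S_k$, with equality only at umbilical points, and $H_n\le r^{-n}$ wherever $\k\in\G_n$.

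Let $\nu_0$ be a unit vector with $\<\nu_0,E\>>c$, and let $x_0$ maximize $\<x,\nu_0\>$ on $\bar\Omega$. Then $x_0\in\S$, because $\<\nu_0,E\>>0$. Suppose $x_0\in\p\S$, and let $\bar\nu$ be the outward normal of $\bar\Omega\cap\p\Pi$ in $\p\Pi$. Then $\nu_0=\sin\alpha\,\bar\nu+\cos\alpha\,E$ with $0\le\alpha<\theta$. This gives $\<\nu_0,\mu\>=\sin(\alpha-\theta)<0$, contradicting maximality. So $x_0$ is an interior point of $\S$, with $\nu=\nu_0$ and $\k\in\bar\G_n$. The area formula for the Gauss map now yields
\[
N\bt\le\int_{\{\k\in\G_n\}}H_nF\,dA\le r^{-n}\int_{\S_k}F\,dA\le r^{k-n}\int_{\S_k}H_kF\,dA=N\bt .
\]
Thus all principal curvatures equal $1/r$ on $\S_k$. In particular, $\S_k$ is both open and closed in $\S$, so it is a union of spheres and caps of radius $r$. Since $\int_{\S_k}F\,dA=N\bt r^n$, it is a single cap.

If a part of $\Omega$ lay outside this cap, the Gauss map argument applied to that part would produce a point of $\S\setminus\S_k$ with $\k\in\G_n$, which is absurd. So $\Omega$ is contained in the region enclosed by the cap. The two sets have the same volume, and therefore $\S=\S_k$.
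\end{proof}

\begin{proof}[\textbf{Proof of Corollaries \ref{corAF} and \ref{corMink}}]
If $\S$ is $k$-convex, then $H_k=0$ on $\S\setminus\S_k$. So Corollary \ref{corAF} follows from Theorem \ref{main} and \eqref{bdry}. For arbitrary $\S$, \eqref{bdry} with $k=1$ gives
\[
\int_\S|H|\,dA-\sin\theta\cos\theta\,|\p\S|=\int_\S\big(|H|+\cos\theta\,H\<\nu,e\>\big)\,dA\ge\int_{\{H>0\}}HF\,dA ,
\]
and Corollary \ref{corMink} follows from Theorem \ref{main} with $k=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{closed}}]
Repeat the preceding arguments with $\S=\p\Omega$ and
\[
\Pi=K=G=\R^N,\qquad c=0,\qquad\Xi=\xi(P),\qquad\beta=\sqrt{1+|x|^2},
\]
and with $|\mathbb B^N|=|\xi(\R^N)|$ in place of $\bt$. Condition \eqref{nearwall} is dropped, and all conditions and cases concerning $\p\Pi$ are void. In the equality case the Gauss map covers the whole sphere, and $\S_k$ is a single round sphere. The rest is unchanged.
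\end{proof}

\end{document}
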